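\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{conj}{Conjecture}[section]
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The size of the fundamental solution of Pell's equation]{The fundamental solution of Pell's equation\\ is almost always superpolynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\eps_D$ be the fundamental solution of $x^2-Dy^2=1$. We prove that, for every $K$, the inequality $\eps_D>D^K$ holds for almost all $D$, with a power-saving bound for the exceptions. This was known for $K<3$ by work of Reuss, following Hooley and Fouvry--Jouve. More precisely, we show that $\log\eps_D>(\log D)^{3/2}/\log\log D$ for almost all $D$. As a consequence, the sum of the class numbers of the real quadratic fields of discriminant up to $X$ is $O(X^{3/2}(\log X)^{-3/2}\log\log X)$. The lower bound for $\eps_D$ also holds in very short intervals, and along the values of any polynomial once the parametric solutions are set aside.
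\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In 1984, Hooley \cite{Hoo} proposed a precise conjecture describing how often Pell's equation has a small solution. For a positive non-square integer $D$, let $\eps_D=x+y\sqrt D$, where $(x,y)$ is the least solution in positive integers of
\begin{equation}\label{pell}
x^2-Dy^2=1,
\end{equation}
and let
$$
S(X,K):=\#\{D\leqslant X \mid D \text{ is not a square and } \eps_D\leqslant D^K\}.
$$

\begin{conj}[\textbf{Hooley, 1984}]\label{c1}
For every $K>\frac12$ there is a constant $c_K>0$ such that
$$
S(X,K)=c_KX^{1/2}(\log X)^2(1+o(1)).
$$
\end{conj}

One expects that $\log\eps_D=D^{1/2+o(1)}$ for almost all $D$. By Dirichlet's formula, this amounts to the belief, going back to Gauss, that indefinite binary quadratic forms usually have small class number. Both this expectation and Conjecture \ref{c1} contain the following statement, which is the subject of this paper.

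\begin{conj}[\textbf{Density form of Hooley's conjecture}]\label{c2}
For every $K$ one has $S(X,K)=o(X)$.
\end{conj}

Hooley proved Conjecture \ref{c1} for $K\leqslant 1$. Beyond this range, lower bounds for $S(X,K)$ were obtained by Fouvry \cite{Fou}, Bourgain \cite{Bou} and Xi \cite{Xi}, while upper bounds have proved harder to come by. Conjecture \ref{c2} was established for $K<\frac32$ by Hooley \cite{Hoo} and for $K<\frac74$ by Fouvry and Jouve \cite{FJ1}. The latter authors \cite{FJ2} also found, for each $K<3$, a positive density of discriminants with $\eps_D>D^K$. Reuss \cite{Reu} then used the approximate determinant method to prove Conjecture \ref{c2} for all $K<3$, and to our knowledge this is the largest range available. Much larger units are known along very sparse sequences: Yamamoto \cite{Yam} constructed infinitely many $D$ with $\log\eps_D\gg(\log D)^3$.

We prove Conjecture \ref{c2} in the following stronger form.

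\begin{theo}\label{t1}
For every $K\geqslant1$ we have
\begin{equation}\label{power}
S(X,K)\ll_K X^{1-10^{-6}/K^2}.
\end{equation}
Moreover, for every $M>0$, all but $O_M(X(\log X)^{-M})$ of the non-square integers $D\leqslant X$ satisfy
\begin{equation}\label{almost}
\log\eps_D>\frac{(\log X)^{3/2}}{\log\log X}.
\end{equation}
\end{theo}

The exceptional set is so small that \eqref{almost} also holds for almost all primes $D\leqslant X$. Furthermore, if $l(D)$ is the period of the continued fraction of $\sqrt D$, then the classical inequality $\eps_D<(4D)^{l(D)}$ shows that $l(D)\gg(\log D)^{1/2}/\log\log D$ for almost all $D$.

Next, let $h(d)$ and $R(d)$ be the class number and the regulator of the real quadratic field of discriminant $d$. Siegel's mean value theorem \cite{Sie} implies that
\begin{equation}\label{siegel}
\sum_{d\leqslant X}h(d)R(d)\ll X^{3/2}.
\end{equation}
Together with the trivial bound $R(d)\gg\log d$, this gives $\sum_{d\leqslant X}h(d)\ll X^{3/2}/\log X$. Knowing Conjecture \ref{c2} in a bounded range of $K$ only affects the implied constant here. We are able to lower the order of magnitude.

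\begin{theo}\label{t2}
For every $M>0$, all but $O_M(X(\log X)^{-M})$ of the real quadratic fields of discriminant $d\leqslant X$ satisfy $R(d)>\frac16(\log X)^{3/2}/\log\log X$. Moreover,
$$
\sum_{d\leqslant X}h(d)\ll \frac{X^{3/2}\log\log X}{(\log X)^{3/2}}.
$$
\end{theo}

Both theorems follow from a local result, which we prove along the values of an arbitrary non-constant polynomial $f\in\Z[t]$ with positive leading coefficient. Here identities such as $(2t^2+1)^2-(t^2+1)(2t)^2=1$ have to be taken into account. Let $n$ be an integer for which $f(n)$ is a positive non-square. We say that $n$ is \emph{parametric} if there are $U,V\in\Q[t]$ with
$$
U^2-fV^2=1\qquad\text{and}\qquad \eps_{f(n)}^2=U(n)+V(n)\sqrt{f(n)},
$$
and that $n$ is \emph{sporadic} otherwise. Comparing leading terms, one sees that there are no parametric integers if $f$ has odd degree or if its leading coefficient is not a square. Schinzel \cite{Sch} determined the polynomials for which $l(f(n))$ is bounded. The next theorem shows that small units which are not parametric are always rare.

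\begin{theo}\label{t3}
Let $f\in\Z[t]$ be non-constant with positive leading coefficient, and let $X$ be sufficiently large in terms of $f$. Suppose that
$$
\log X\leqslant L\leqslant\frac{(\log X)^{3/2}}{\log\log X},\qquad\text{and put}\qquad \Delta:=\frac{(\log X)^3}{L^2}.
$$
Let $I$ be a set of at least $e^{\Delta/1000}$ consecutive integers contained in $[X^{9/10},X]$. Then
$$
\#\{n\in I\mid n\text{ is sporadic and }\log\eps_{f(n)}\leqslant L\}\leqslant |I|\exp\Big(-10^{-5}\,\frac{\Delta\log\Delta}{\log\log X}\Big).
$$
\end{theo}

In particular, \eqref{almost} holds for almost all $D$ in \emph{every} subinterval of $[X^{9/10},X]$ of length $\exp((\log\log X)^2)$.

\begin{remark}
We do not prove Conjecture \ref{c1}, and the exponent in \eqref{power} is far from the expected value $\frac12$. No attempt has been made to optimise the numerical constants. The exponent $\frac32$, on the other hand, is the limit of our argument, which needs $\Delta$ to be large.
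\end{remark}

The proof of Theorem \ref{t3} goes as follows. A solution of \eqref{pell} gives an approximation $x/y$ to $\sqrt D$ which is better, by a factor of about $\sqrt D$, than what Dirichlet's theorem guarantees. We consider all the $D=f(N+t)$ with $t$ in a very short interval and with $\eps_D$ of a given size. On such an interval $\sqrt{f(N+t)}$ is a rapidly convergent power series in $t$. The box principle then produces polynomials $A$ and $B$ for which $B(t)/A(t)$ approximates this function, for all $t$ at once, almost as well as Dirichlet's theorem would for a single $t$. By taking the degree large, of order $(L/\log N)^2$, we make the loss smaller than the spare factor $\sqrt D$. This forces $x/y=B(t)/A(t)$ for every solution under consideration. Equation \eqref{pell} now expresses the integer $y^2$ as the value at $t$ of a fixed rational function. If this function is a polynomial, the solutions are parametric. If it is not, the values of its denominator must divide a fixed resultant, and we show that this seldom happens.

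The idea of trapping the rational points near a short analytic arc on an auxiliary algebraic curve comes from the determinant method of Bombieri and Pila \cite{BP}. Its approximate form was developed by Huxley \cite{Hux} and Heath-Brown \cite{HB}, and was first applied to the present problem by Reuss \cite{Reu}. Instead of a determinant we use an auxiliary function with small Taylor coefficients, a device from transcendence theory due to Waldschmidt \cite{Wal}. What allows us to reach every $K$, and then to go beyond polynomial size, is that both steps are carried out with the degree in $t$ unbounded.

In Section \ref{aux} we construct the polynomials $A$ and $B$. In Section \ref{values} we bound the number of integer values of a rational function, uniformly in its degree and its coefficients. We prove Theorem \ref{t3} in Section \ref{p3}, and we deduce Theorems \ref{t1} and \ref{t2} in Section \ref{p12}.

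\section*{Notations}

The \emph{length} of a polynomial is the sum of the absolute values of its coefficients. If $P=c\prod_i(t-\gamma_i)$, its Mahler measure is $\mathcal M(P)=|c|\prod_i\max(1,|\gamma_i|)$. We recall that $\mathcal M$ is multiplicative, that $\mathcal M(P)$ is at most the length of $P$, and that $\mathcal M(P)\geqslant1$ for all non-zero $P\in\Z[t]$. We write $\|x\|$ for the distance from $x$ to the nearest integer. In Sections \ref{aux} and \ref{p3} the polynomial $f$ is as in Theorem \ref{t3}, and the implied constants may depend on $f$ but on nothing else. In Section \ref{values} they are absolute.

\section{The auxiliary polynomials}\label{aux}

Let $N$ be a large integer and put $F(t):=f(N+t)$. If $t$ is a positive integer and $F(t)$ is not a square, we write $\eps_{F(t)}=x_t+y_t\sqrt{F(t)}$. The following lemma shows that, in a short interval, all the fundamental solutions of a given size lie on the graph of a single rational function.

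\begin{lemma}\label{l1}
Let $N$ be sufficiently large in terms of $f$. Let $L\geqslant\log N$ and $\lambda\leqslant L$, and let $H\geqslant2$ satisfy
\begin{equation}\label{condH}
\log H\leqslant\frac{(\log N)^3}{1000L^2}.
\end{equation}
Let $\T$ be the set of integers $1\leqslant t\leqslant H$ such that $F(t)$ is not a square and $\lambda-1<\log\eps_{F(t)}\leqslant\lambda$. Then there are $A,B\in\Z[t]$ with $A\neq0$, of degree at most $81(L/\log N)^2$ and with coefficients of absolute value at most $e^{2L}$, such that
$$
A(t)x_t=B(t)y_t\qquad\text{for all }t\in\T.
$$
\end{lemma}

\begin{proof}
We may assume that $\T$ is not empty. Let $\Theta:=N^{(\deg f)/2}$, so that $\Theta\geqslant N^{1/2}$. For complex $t$ with $|t|\leqslant N/2$ we have $|F(t)|\asymp\Theta^2$. Hence $F$ has a holomorphic square root $\theta$ in a neighbourhood of this disc which is positive on $[-N/2,N/2]$. Its Taylor coefficients are real, and Cauchy's inequality gives
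\begin{equation}\label{cauchy}
|\theta(t)|\asymp\Theta\quad(|t|\leqslant N/2),\qquad \theta(t)=\sum_{j\geqslant0}\theta_jt^j,\qquad \theta_j\ll\Theta\,(2/N)^j.
\end{equation}
Since $\eps_{F(t)}>\theta(t)$ for $t\in\T$, we have $e^\lambda\gg\Theta$.

Put $\kappa:=L/\log N\geqslant1$ and
$$
m:=\lceil4\kappa\rceil,\qquad b:=\lceil16\kappa m\rceil,\qquad \alpha:=e^{\lambda}N^{-1/8},\qquad\beta:=\Theta e^{-\lambda}N^{-1/8}.
$$
Then $m\leqslant5\kappa$ and $b\leqslant81\kappa^2$. Condition \eqref{condH} reads $\log H\leqslant(\log N)/(1000\kappa^2)$, and so
\begin{equation}\label{Hb}
H^{b+m}\leqslant N^{1/10}.
\end{equation}
We also note that
\begin{equation}\label{ab}
\alpha\beta\geqslant N^{1/4},\qquad\alpha\Theta=\beta e^{2\lambda},\qquad\beta\ll N^{-1/8}.
\end{equation}
In particular $\beta<1$.

Given a polynomial $A=\sum_{j<b}a_jt^j$, write $A(t)\theta(t)=\sum_{j\geqslant0}c_j(A)t^j$. Each $c_j$ is a real linear form in $a_0,\dots,a_{b-1}$. If $|a_j|\leqslant\alpha$ for all $j$, then \eqref{cauchy} and \eqref{ab} give
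\begin{equation}\label{cj}
|c_j(A)|\leqslant\alpha\sum_{i\geqslant0}|\theta_i|\ll\beta e^{2\lambda}.
\end{equation}
There are more than $\alpha^b$ polynomials $A$ with integer coefficients $0\leqslant a_j\leqslant\alpha$, and we sort them into boxes as follows. For each $j<b$ we divide $[0,1)$ into at most $2/\beta$ intervals of length at most $\beta$, and record which of them contains the fractional part of $c_j(A)$. For each $j$ with $b\leqslant j<b+m$ we divide the range allowed by \eqref{cj} into at most $e^{3L}$ intervals of length at most $\beta$, and record which of them contains $c_j(A)$. The number of boxes is at most $(2/\beta)^be^{3Lm}$. This is less than $\alpha^b$, because
$$
(\alpha\beta/2)^b\geqslant N^{b/5}\geqslant e^{16Lm/5}>e^{3Lm}.
$$
Subtracting two polynomials in the same box, we obtain a non-zero $A\in\Z[t]$ of degree less than $b$, with coefficients of absolute value at most $\alpha$, such that
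$$
\|c_j(A)\|\leqslant\beta\quad(0\leqslant j<b),\qquad|c_j(A)|\leqslant\beta\quad(b\leqslant j<b+m).
$$
Let $B$ be the polynomial of degree less than $b$ whose $j$-th coefficient is an integer nearest to $c_j(A)$. By \eqref{ab} and \eqref{cj}, the coefficients of $A$ and $B$ are at most $e^{2L}$ in absolute value when $N$ is large.

Now let $0\leqslant t\leqslant H$. As $H\geqslant2$, we have $|A(t)|\leqslant\alpha H^b$. The terms of degree less than $b+m$ contribute at most $\beta H^{b+m}$ to $|A(t)\theta(t)-B(t)|$. The remaining terms only involve the $\theta_i$ with $i>m$. Since $2H/N\leqslant N^{-1/2}$ and $N^{-m/2}\leqslant e^{-2L}\leqslant e^{-2\lambda}$, their contribution is at most
$$
\alpha H^b\sum_{i>m}|\theta_i|H^i\ll\alpha\Theta H^bN^{-m/2}\leqslant\beta H^b.
$$
By \eqref{Hb} we conclude that
$$
|A(t)|\leqslant\alpha N^{1/10},\qquad|A(t)\theta(t)-B(t)|\ll\beta N^{1/10}\qquad(0\leqslant t\leqslant H).
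$$

Finally, let $t\in\T$. Then $0<x_t-y_t\theta(t)=\eps_{F(t)}^{-1}<e^{1-\lambda}$ and $0<y_t<\eps_{F(t)}/\theta(t)\ll e^\lambda/\Theta$. Therefore
\begin{align*}
|A(t)x_t-B(t)y_t|&\leqslant|A(t)|\,\big(x_t-y_t\theta(t)\big)+y_t\,|A(t)\theta(t)-B(t)|\\
&\ll N^{1/10}\big(\alpha e^{-\lambda}+\beta e^{\lambda}/\Theta\big)=2N^{-1/40}.
\end{align*}
The left-hand side is an integer, so it vanishes when $N$ is large enough.
\end{proof}

\section{Integer values of rational functions}\label{values}

We need to bound the number of $t\leqslant H$ for which the value $g(t)$ of a polynomial divides a fixed integer. The degree of $g$ may be much larger than $\log H$. The next lemma reduces the problem to linear polynomials.

\begin{lemma}\label{l2}
Let $g\in\Z[t]$ be a primitive polynomial of degree $k\geqslant1$ and let $\rho$ be a non-zero integer. Then there are integers $r_1,\dots,r_k$ such that every $t\in\Z$ with $g(t)\mid\rho$ satisfies
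$$
|g(t)|\leqslant\prod_{i=1}^k\gcd(t-r_i,\rho).
$$
\end{lemma}

\begin{proof}
Fix a prime $p\mid\rho$. Let $v$ be the valuation of $\overline{\Q}_p$ with $v(p)=1$, and write $g=c\prod_{i=1}^k(t-\gamma_i)$ over $\overline{\Q}_p$. Since $g$ is primitive, Gauss's lemma gives $v(c)+\sum_i\min(0,v(\gamma_i))=0$. For $t\in\Z$ we have $\min(0,v(t-\gamma_i))=\min(0,v(\gamma_i))$, and hence
\begin{equation}\label{gauss}
v(g(t))=\sum_{i=1}^k\max\big(0,v(t-\gamma_i)\big).
\end{equation}
Put $w_i(t):=\min\big(v(\rho),\max(0,v(t-\gamma_i))\big)$. This depends only on $t$ modulo $p^{v(\rho)}$, so it attains its maximum over $\Z$ at some integer $r_{i,p}$. We claim that
$$
v(t-r_{i,p})\geqslant w_i(t)\qquad\text{for all }t\in\Z.
$$
This is clear if $w_i(t)=0$. Otherwise both $v(t-\gamma_i)$ and $v(r_{i,p}-\gamma_i)$ are at least $w_i(t)$, and the claim follows from the ultrametric inequality.

If $g(t)\mid\rho$, then each summand in \eqref{gauss} is at most $v(\rho)$, so that
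$$
v(g(t))=\sum_{i=1}^kw_i(t)\leqslant\sum_{i=1}^k\min\big(v(\rho),v(t-r_{i,p})\big).
$$
By the Chinese remainder theorem we can choose $r_i$ congruent to $r_{i,p}$ modulo $p^{v(\rho)}$ for every $p\mid\rho$. Then $g(t)$ divides $\prod_i\gcd(t-r_i,\rho)$ whenever it divides $\rho$.
\end{proof}

\begin{lemma}\label{l3}
There is an absolute constant $C>0$ with the following property. Let $z\geqslant16$, $H\geqslant2$ and $0<\sigma\leqslant\frac12$. Let $P,Q\in\Z[t]$ be non-zero polynomials of degree at most $z$ and length at most $e^z$, such that $P/Q\notin\Q[t]$. Then
$$
\#\{1\leqslant t\leqslant H\mid Q(t)\neq0\text{ and }Q(t)\text{ divides }P(t)\}\ll z^3H^{1-\sigma/2}\exp\big(Cz^{2\sigma}\log\log z\big).
$$
\end{lemma}

\begin{proof}
Dividing $P$ and $Q$ by their greatest common divisor in $\Z[t]$, we obtain coprime polynomials $P_1$ and $Q_1$, and $Q_1$ is not constant. Let $g$ be the primitive part of $Q_1$, let $k$ be its degree, and let $\rho\neq0$ be the resultant of $g$ and $P_1$. If $t$ is one of the integers being counted, then $g(t)\mid P_1(t)$. Since $\rho\in g\Z[t]+P_1\Z[t]$, it follows that $g(t)\mid\rho$.

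We have $\mathcal M(g)\leqslant\mathcal M(Q)\leqslant e^z$, and likewise $\mathcal M(P_1)\leqslant e^z$. Writing the resultant as a product over pairs of roots and using $|\gamma-\gamma'|\leqslant2\max(1,|\gamma|)\max(1,|\gamma'|)$, we find that
$$
|\rho|\leqslant2^{z^2}\mathcal M(g)^z\mathcal M(P_1)^z\leqslant e^{3z^2}.
$$
In particular $\rho$ has at most $5z^2$ prime factors.

At most $3zH^{1/2}$ integers lie within distance $H^{1/2}$ of a complex root of $g$, and we discard them. The remaining $t$ satisfy $|g(t)|\geqslant H^{k/2}$. By Lemma \ref{l2}, each of them has $\gcd(t-r_i,\rho)\geqslant H^{1/2}$ for some $i\leqslant k$. Let $q$ be the least divisor of this greatest common divisor with $q\geqslant H^{1/2}$. If $q$ is composite, it is a product of two numbers smaller than $H^{1/2}$. Thus either $q\leqslant H$, or $q$ is a prime larger than $H$. For given $i$ and $q$, the congruence $t\equiv r_i\pmod q$ has at most $2H/q$ solutions in $[1,H]$ in the first case, and at most one in the second. The number we want to estimate is therefore at most
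\begin{equation}\label{count}
3zH^{1/2}+z\Big(5z^2+2H\sum_{q\mid\rho,\ q\geqslant H^{1/2}}\frac1q\Big).
\end{equation}

We bound the last sum by Rankin's trick. As $-\log(1-x)\leqslant2x$ for $0\leqslant x\leqslant2^{-1/2}$, we have
$$
\sum_{q\mid\rho,\ q\geqslant H^{1/2}}\frac1q\leqslant H^{-\sigma/2}\prod_{p\mid\rho}\big(1-p^{\sigma-1}\big)^{-1}\leqslant H^{-\sigma/2}\exp\Big(2\sum_{p\mid\rho}p^{\sigma-1}\Big).
$$
Separating the primes up to $z^2$ from the others, we get
$$
\sum_{p\mid\rho}p^{\sigma-1}\leqslant z^{2\sigma}\sum_{p\leqslant z^2}\frac1p+5z^2\cdot z^{2\sigma-2}\ll z^{2\sigma}\log\log z.
$$
Inserting these bounds into \eqref{count} proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{t3}}\label{p3}

For brevity we write $\ell:=\log X$, $\ell_2:=\log\ell$ and $\ell_3:=\log\ell_2$. The hypothesis on $L$ says that $\ell_2^2\leqslant\Delta\leqslant\ell$. We set
$$
\Omega:=\frac{\Delta\log\Delta}{\ell_2},\qquad H:=\big\lceil e^{\Delta/2000}\big\rceil,\qquad z:=\ell^{3/2},\qquad\sigma:=\frac{\log\Delta}{9\ell_2}.
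$$
Then $0<\sigma\leqslant\frac19$, and
\begin{equation}\label{param}
z^{2\sigma}=\Delta^{1/3},\qquad H^{-\sigma/2}\leqslant e^{-\Omega/36000},\qquad\Omega\geqslant2\Delta^{1/2}\ell_3\geqslant2\ell_2\ell_3.
\end{equation}
Since $H\leqslant|I|$ for large $X$, we can cover $I$ by at most $2|I|/H$ blocks $\{N+1,\dots,N+H\}$ with $X^{9/10}-1\leqslant N\leqslant X$. For such $N$ and large $X$ we have $L\geqslant\log N$ and
$$
\log H\leqslant\frac{\Delta}{2000}+1\leqslant\frac{7\Delta}{10000}\leqslant\frac{(\log N)^3}{1000L^2},
$$
so the hypotheses of Lemma \ref{l1} are satisfied.

Fix a block and one of the at most $L+1$ positive numbers $\lambda$ among $L,L-1,L-2,\dots$. Let $F$, $\T$, $A$ and $B$ be as in Lemma \ref{l1}, and let
$$
\T^*:=\{t\in\T\mid A(t)\neq0\text{ and }N+t\text{ is sporadic}\}.
$$
We shall bound $|\T^*|$, and we may assume that $\T^*$ is not empty. Put
$$
P:=A^2,\qquad Q:=B^2-FA^2.
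$$
For $t\in\T^*$, the relation $B(t)y_t=A(t)x_t$ and Pell's equation give
\begin{equation}\label{key}
Q(t)\,y_t^2=A(t)^2\big(x_t^2-F(t)y_t^2\big)=P(t)\neq0.
\end{equation}
Thus $Q(t)\neq0$ and $Q(t)$ divides $P(t)$.

We claim that $W:=P/Q$ is not a polynomial. Suppose that it is, and set
$$
U:=\frac{B^2+FA^2}{Q}=1+2FW,\qquad V:=\frac{2AB}{Q}.
$$
Then $U^2-FV^2=1$ and $U\in\Q[t]$. Since $V^2=4W(1+FW)$ is a polynomial, so is $V$. For $t\in\T^*$ we have $W(t)=y_t^2$ by \eqref{key}, and $B(t)/A(t)=x_t/y_t$. Hence
$$
U(t)=1+2F(t)y_t^2=x_t^2+F(t)y_t^2,\qquad V(t)=2W(t)\frac{B(t)}{A(t)}=2x_ty_t.
$$
In other words $\eps_{F(t)}^2=U(t)+V(t)\sqrt{F(t)}$. After translating the variable by $N$, this says that $N+t$ is parametric, contrary to the definition of $\T^*$. The claim follows.

By Lemma \ref{l1}, the polynomials $P$ and $Q$ have degree $O(L^2/\ell^2)$. As $F$ has length $O(N^{\deg f})$, their length is $\exp(O(L))$. Since $L\leqslant z/\ell_2$, for large $X$ they have degree at most $z$ and length at most $e^z$. Lemma \ref{l3} and \eqref{param} now give
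$$
|\T^*|\ll z^3H\exp\Big(-\frac{\Omega}{36000}+O\big(\Delta^{1/3}\ell_3\big)\Big).
$$
The number of $t\in\T$ with $A(t)=0$ is at most $z$, so it satisfies the same bound. Summing over $\lambda$ and over the blocks, we obtain
$$
\#\{n\in I\mid n\text{ is sporadic and }\log\eps_{f(n)}\leqslant L\}\leqslant|I|\exp\Big(-\frac{\Omega}{36000}+O\big(\ell_2+\Delta^{1/3}\ell_3\big)\Big).
$$
By the last inequalities in \eqref{param}, the error term is $o(\Omega)$ as $X\to\infty$, uniformly in $L$. Theorem \ref{t3} follows. \qed

\section{Proof of Theorems \ref{t1} and \ref{t2}}\label{p12}

\begin{proof}[Proof of Theorem \ref{t1}]
We apply Theorem \ref{t3} to $f(t)=t$, for which every positive non-square is sporadic, and we take for $I$ the set of all integers in $[X^{9/10},X]$. For large $X$, and for $L$ in the range of that theorem, we get
\begin{equation}\label{global}
\#\{D\leqslant X\mid D\text{ is not a square and }\log\eps_D\leqslant L\}\leqslant X^{9/10}+Xe^{-10^{-5}\Omega},
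\end{equation}
where $\Omega=\Delta\log\Delta/\log\log X$ as before.

First take $L=K\log X$ with $K\geqslant1$ fixed. Then $\Delta=K^{-2}\log X$ and $\Omega\sim K^{-2}\log X$, so \eqref{global} implies \eqref{power}.

Next take $L=(\log X)^{3/2}/\log\log X$. Then $\Delta=(\log\log X)^2$ and $\Omega=2\log\log X\,\log\log\log X$. The right-hand side of \eqref{global} is then $O_M(X(\log X)^{-M})$ for every $M$, which proves the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $\mathcal O$ be the ring of integers of the real quadratic field of discriminant $d$, and let $\eta>1$ be its fundamental unit, so that $R(d)=\log\eta$. The group $(\mathcal O/2\mathcal O)^\times$ has order at most $3$. Hence $\eta^6$ belongs to $\Z+2\mathcal O=\Z[\sqrt d]$, and it has norm $1$. It follows that $\log\eps_d\leqslant6R(d)$, and the first assertion is a consequence of Theorem \ref{t1}.

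Now let $L:=(\log X)^{3/2}/\log\log X$. By \eqref{siegel}, the fields with $R(d)>L/6$ contribute at most
$$
\frac6L\sum_{d\leqslant X}h(d)R(d)\ll\frac{X^{3/2}}{L}
$$
to the sum of the class numbers. By the first assertion with $M=3$, there are $O(X(\log X)^{-3})$ other fields with $d\leqslant X$. For these we use Dirichlet's formula $2h(d)R(d)=\sqrt d\,L(1,\chi_d)$, together with the bounds $L(1,\chi_d)\ll\log d$ and $R(d)\gg1$, to see that $h(d)\ll X^{1/2}\log X$. Their total contribution is $O(X^{3/2}(\log X)^{-2})$, which completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BP} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. \textbf{59} (1989), 337--357.

\bibitem{Bou} J. Bourgain, \emph{A remark on solutions of the Pell equation}, Int. Math. Res. Not. IMRN (2015), no.~10, 2841--2855.

\bibitem{Fou} \'E. Fouvry, \emph{On the size of the fundamental solution of the Pell equation}, J. Reine Angew. Math. \textbf{717} (2016), 1--33.

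\bibitem{FJ1} \'E. Fouvry and F. Jouve, \emph{Size of regulators and consecutive square-free numbers}, Math. Z. \textbf{273} (2013), 869--882.

\bibitem{FJ2} \'E. Fouvry and F. Jouve, \emph{A positive density of fundamental discriminants with large regulator}, Pacific J. Math. \textbf{262} (2013), 81--107.

\bibitem{HB} D. R. Heath-Brown, \emph{Square-free values of $n^2+1$}, Acta Arith. \textbf{155} (2012), 1--13.

\bibitem{Hoo} C. Hooley, \emph{On the Pellian equation and the class number of indefinite binary quadratic forms}, J. Reine Angew. Math. \textbf{353} (1984), 98--131.

\bibitem{Hux} M. N. Huxley, \emph{The rational points close to a curve}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{21} (1994), 357--375.

\bibitem{Reu} T. Reuss, \emph{Pairs of $k$-free numbers, consecutive square-full numbers}, preprint, arXiv:1212.3150.

\bibitem{Sch} A. Schinzel, \emph{On some problems of the arithmetical theory of continued fractions}, Acta Arith. \textbf{6} (1961), 393--413; \emph{II}, ibid. \textbf{7} (1962), 287--298.

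\bibitem{Sie} C. L. Siegel, \emph{The average measure of quadratic forms with given determinant and signature}, Ann. of Math. (2) \textbf{45} (1944), 667--685.

\bibitem{Wal} M. Waldschmidt, \emph{Transcendance et exponentielles en plusieurs variables}, Invent. Math. \textbf{63} (1981), 97--127.

\bibitem{Xi} P. Xi, \emph{Counting fundamental solutions to the Pell equation with prescribed size}, Compos. Math. \textbf{154} (2018), 2379--2402.

\bibitem{Yam} Y. Yamamoto, \emph{Real quadratic number fields with large fundamental units}, Osaka J. Math. \textbf{8} (1971), 261--270.

\end{thebibliography}

\end{document}
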